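\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Weighted inertia-energy minimizers]{Convergence and non-convergence of weighted inertia-energy minimizers for nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

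\begin{abstract}
We prove that minimizers of the weighted inertia-energy functionals for forced defocusing wave equations converge along subsequences, with the exact energy inequality, as soon as the $L^2$ norm of the forcing term is Laplace transformable in time. We then show that subsequences cannot be avoided, even without forcing. For $N\ge3$ and potentials $|w|^r/r$ with $r>6$, there are compactly supported finite energy data whose minimizers have two different limit points. In particular, for every supercritical power in three dimensions, weak solutions satisfying the energy inequality are not unique.
\end{abstract}

\maketitle

\noindent{\bf AMS Classification Numbers:} 35L71, 35A02, 49J45

\section{Introduction}

Let $r>1$. We study the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
w''-\Delta w=-|w|^{r-2}w+G(t,x,w)&\text{in }(0,\infty)\times\R^N,\\
w(0,\cdot)=w_0,\quad w'(0,\cdot)=w_1,
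\end{cases}
\end{equation}
through the minimizers $w_\eps$, under the same initial conditions, of the \emph{weighted inertia-energy} (WIE) functionals
\[
\mathcal F_\eps(w)=\int_0^\infty\!\!\int_{\R^N}e^{-t/\eps}\Big\{\frac{\eps^2}2|w''|^2+\frac12|\nabla w|^2+\frac1r|w|^r-F(t,x,w)\Big\}\,dx\,dt .
\]
Primes denote time derivatives, and $G=\partial F/\partial v$ is the derivative of $F(t,x,v)$ in its last variable.

De Giorgi \cite{DG} conjectured that $w_\eps$ converges as $\eps\to0$ to a solution of \eqref{eq} when $F=0$, $r$ is even and the data are in $C_c^\infty$. After a finite horizon result of Stefanelli \cite{S}, Serra and Tilli \cite{ST,ST2} proved convergence \emph{along subsequences}, for data in $H^1\cap L^r$, to a weak solution satisfying the energy inequality. The whole family converges when such solutions are unique. This is the case for subcritical powers \cite{GV}, and also as long as a smooth solution exists \cite{Str}. For supercritical powers, $r>2N/(N-2)$, the uniqueness of the limit was left open; see the introduction of \cite{MP} and the survey \cite{S2}.

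Forcing terms were first treated by Tentarelli and Tilli \cite{TT}, who replace the force by an $\eps$-dependent approximation. Mainini and Percivale \cite[Theorem 2.1]{MP} kept the given force. Setting $f=\sup_v|G|$, they assume that $\|f(t,\cdot)\|_{L^2}$ is locally bounded and that its square is Laplace transformable, and they obtain convergence along subsequences.

We prove two results. Theorem \ref{thmA} strengthens the theorem of \cite{MP}: it only asks that $\|f(t,\cdot)\|_{L^2}$ be Laplace transformable, and it gives the energy inequality with the exact work of the force. Theorem \ref{thmB}, our main result, shows that the passage to subsequences in these theorems is necessary. For $N\ge3$, $r>6$ and $F=0$ we construct data in the class of \cite{ST,MP} for which $(w_\eps)$ does not converge. For $N=3$ this covers all supercritical powers. Our data are not smooth, so De Giorgi's conjecture for $C_c^\infty$ data remains open.

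The two limit points are different finite energy solutions of the unforced equation with the same data, and both satisfy the energy inequality. We know of no earlier example of this. The closest results concern loss of regularity \cite{L}, blow-up from smooth data in dimensions $N\ge4$ \cite{CIP,SWZ}, and non-uniqueness of very rough solutions for equations with derivative nonlinearities \cite{QZ}.

The datum $w_0$ is a sum of rescaled copies of one high frequency free wave. This wave focuses on many thin layers at several prescribed times. At each of them the linearized potential acts like a large multiple of a Dirac mass in time, so perturbations are amplified at every scale. On the other hand, $w_0$ changes sign under a rotation by a small angle, and the solution is stable within this symmetry class. Minimizers inherit the symmetry, which lets us identify their limit. Finally we add tiny non-symmetric velocities at a sparse sequence of scales, each undoing the effect of the previous one.

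Deducing non-uniqueness from an instability present at all scales is the strategy of Jia and \v Sver\'ak \cite{JS} and Vishik \cite{V}; see also \cite{ABC}. That nonnegative time-dependent potentials can amplify waves is known from \cite{CPR}. Lack of selection along alternating scales appears, for transport equations, in \cite{CCS}. We use weighted pointwise estimates in the spirit of John \cite{J} and the relative energy method of Struwe \cite{Str}. The inner variations and the approximate energy in Section \ref{secmin} come from \cite{ST,ST2,TT}, and the test functions giving \eqref{EL} come from \cite{MP}.

\subsection*{Plan of the paper}
Section \ref{secmain} contains the statements. Section \ref{secmin} studies minimizers, and Section \ref{secA} proves Theorem \ref{thmA}. In Section \ref{secU} we construct the unstable solutions, and in Section \ref{secB} we prove Theorem \ref{thmB}. The focusing free wave is built in the Appendix.

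\section{Main results}\label{secmain}

\subsection{Assumptions}
We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R^N)$. The function $F(t,x,v)$ is measurable in $(t,x)$ and $C^1$ in $v$. Subtracting $F(t,x,0)$ does not affect the minimization, so we normalize $F(t,x,0)=0$. With $f(t,x)=\sup_v|G(t,x,v)|$, our only assumption is
\begin{equation}\label{hyp}
\int_0^\infty e^{-t/\eps_F}\|f(t)\|\,dt<\infty\qquad\text{for some }\eps_F>0 .
\end{equation}

\subsection{Energy functionals}
Let $H=H^1(\R^N)\cap L^r(\R^N)$ and $W(v)=\frac12\|\nabla v\|^2+\frac1r\|v\|_{L^r}^r$. Given $w_0,w_1\in H$, we minimize $\mathcal F_\eps$ over the set $\mathcal V_\eps$ of all $w\in H^2_{loc}([0,\infty);L^2)$ such that
\[
w(0)=w_0,\qquad w'(0)=w_1,\qquad \int_0^\infty e^{-t/\eps}\big(\|w''\|^2+W(w)\big)\,dt<\infty .
\]
If $F=0$ the functional is strictly convex, so there is at most one minimizer.

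A \emph{weak solution} of \eqref{eq} is a distributional solution which attains the initial data and satisfies $w\in L^\infty(0,T;H)$, $w'\in L^\infty(0,T;L^2)$ and $w''\in L^1(0,T;H')$ for all $T>0$. Its energy is $\mathcal E(t)=\frac12\|w'(t)\|^2+W(w(t))$.

\subsection{Statements}

\begin{theorem}\label{thmA}
Let $N\ge1$, $r>1$, $w_0,w_1\in H$, and assume \eqref{hyp}. For $0<\eps\le\eps_F/2$ the functional $\mathcal F_\eps$ has a minimizer $w_\eps$ in $\mathcal V_\eps$. Every vanishing sequence has a subsequence along which $w_\eps$ converges a.e., strongly in $L^2_{loc}$ and weakly in $H^1((0,T)\times\R^N)$ for all $T$, to a weak solution $w$ of \eqref{eq}. For all $t\geq0$,
\begin{equation}\label{energy}
\mathcal E(t)\le\mathcal E(0)+\int_0^t\!\!\int_{\R^N}G(s,x,w)\,w'\,dx\,ds,
\qquad
\sqrt{\mathcal E(t)}\le\sqrt{\mathcal E(0)}+\frac1{\sqrt2}\int_0^t\|f(s)\|\,ds .
\end{equation}
\end{theorem}

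\begin{theorem}\label{thmB}
Let $N\ge3$, $r>6$ and $F=0$. There are a compactly supported $w_0\in H$, a function $w_1\in C^1_c(\R^N)$ and two vanishing sequences along which the minimizers $w_\eps$ converge to two different weak solutions of \eqref{eq}. Both satisfy $\mathcal E(t)\le\mathcal E(0)$ for all $t$. In particular, $(w_\eps)$ has no limit as $\eps\to0$, either a.e.\ or in distributions.

If $N=3$, then $w_0$ is smooth away from the origin and belongs to $H^s$ for every $s<\frac32-\frac2{r-2}$.
\end{theorem}

\begin{remark}
By the Cauchy--Schwarz inequality, the assumptions of \cite{MP} imply \eqref{hyp}, and \eqref{energy} implies the energy inequality of \cite{MP}. If $\|f(t)\|$ is not Laplace transformable, $\mathcal F_\eps$ can be unbounded from below \cite[Proposition 4.6]{MP}.
\end{remark}

\begin{remark}
For $N=3$ the bound $r>6$ cannot be replaced by a smaller number, by subcritical uniqueness \cite{GV}, and $\frac32-\frac2{r-2}$ is the scaling-critical Sobolev exponent. For $N\ge4$ we do not treat the supercritical powers $r\le6$.
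\end{remark}

\section{Existence of minimizers and Euler--Lagrange equation}\label{secmin}

For $w\in\mathcal V_\eps$ put $K=\frac12\|w'\|^2$, $D=\frac{\eps^2}2\|w''\|^2$ and $L=D+W(w)$. We use the averages
\[
\cA y(t)=\frac1\eps\int_t^\infty e^{-(s-t)/\eps}y(s)\,ds,\qquad
\cA^2y(t)=\frac1{\eps^2}\int_t^\infty(s-t)e^{-(s-t)/\eps}y(s)\,ds,
\]
which satisfy $\eps(\cA^2y)'=\cA^2y-\cA y$. For $s\ge t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\|w'(s)-w'(t)\|\le e^{\frac{s-t}{2\eps}}\sqrt{2\cA D(t)},\qquad
\|w(s)-w_0-sw_1\|\le2\eps e^{\frac s{2\eps}}\sqrt{2\cA D(0)} .
\end{equation}
We also recall the weighted Hardy inequality
\begin{equation}\label{hardyt}
\int_0^\infty e^{-t/\eps}y^2\,dt\le4\eps^2\int_0^\infty e^{-t/\eps}(y')^2\,dt\qquad\text{if }y(0)=0 .
\end{equation}
For $4\eps\le\eps_F$ set $\gamma_\eps(t)=\int_t^\infty e^{-(s-t)/(4\eps)}\|f(s)\|\,ds$. By \eqref{hyp}, absolute continuity of the integral and Fubini's theorem, for each $T>0$,
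\begin{equation}\label{gamma}
\sup_{[0,T]}\gamma_\eps\to0\quad\text{as }\eps\to0,\qquad \int_0^T\frac{\gamma_\eps}\eps\,dt\le C_T .
\end{equation}

\begin{lemma}\label{exist}
For $2\eps\le\eps_F$ a minimizer exists. For any choice of minimizers, as $\eps\to0$ we have $\cA D(0)\to0$, and $s\mapsto L(\eps s)$ converges to the constant $W(w_0)$ in $L^1(e^{-s}ds)$.
\end{lemma}

\begin{proof}
Let $\bar w=w_0+tw_1$. By \eqref{CS},
\[
\frac1\eps\int_0^\infty\!\!\int e^{-t/\eps}|F(t,x,w)-F(t,x,\bar w)|\,dx\,dt\le2\sqrt{2\cA D(0)}\int_0^\infty e^{-t/(2\eps)}\|f\|\,dt .
\]
So $\cA L(0)$ is bounded along a minimizing sequence $w_n$. A subsequence converges weakly, and in $L^2_{loc}(\R^N)$ for a.e.\ $t$, to some $w\in\mathcal V_\eps$. Since $\|w_n(t)\|\le Ce^{t/(2\eps)}$, we have $\int f|w_n-w|\,dx\to0$ for a.e.\ $t$, and the forcing term passes to the limit by dominated convergence. The other terms are lower semicontinuous, so $w$ is a minimizer.

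Comparing a minimizer with $\bar w$ gives
\[
\cA L(0)\le\int_0^\infty e^{-s}W(w_0+\eps sw_1)\,ds+2\gamma_\eps(0)\sqrt{2\cA D(0)} .
\]
Hence $\limsup\int_0^\infty e^{-s}L(\eps s)\,ds\le W(w_0)$. By \eqref{CS}, $w_\eps(\eps s)\to w_0$ in $L^2$, so $\liminf W(w_\eps(\eps s))\ge W(w_0)$ for each $s$. Both conclusions follow from Fatou's lemma.
\end{proof}

\begin{lemma}\label{approx}
Let $4\eps\le\eps_F$, let $w_\eps$ be a minimizer, and put $G_\eps=G(t,x,w_\eps)$. The approximate energy $E_\eps=K+\cA^2W(w_\eps)$ is finite and locally absolutely continuous, and
\begin{gather}
E_\eps'\le(\cA^2G_\eps,w_\eps')+C\gamma_\eps^2/\eps,\qquad
\limsup_{\eps\to0}E_\eps(0)\le\tfrac12\|w_1\|^2+W(w_0),\label{Eineq}\\
w_\eps''=\cA^2\big(G_\eps+\Delta w_\eps-|w_\eps|^{r-2}w_\eps\big)\quad\text{in }H' .\label{EL}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth, zero near $0$ and constant for large $t$. We differentiate $\mathcal F_\eps(w_\eps(t-\delta\zeta(t)))$ at $\delta=0$. The terms without $F$ are differentiated after a change of the time variable. The forcing term is differentiated by dominated convergence, since its difference quotients are bounded by $Ce^{-t/(2\eps)}\|f(t)\|$. We obtain
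\begin{equation}\label{inner}
\int_0^\infty e^{-t/\eps}\Big[\Big(\zeta'-\frac\zeta\eps\Big)L-4\zeta'D-\eps^2\zeta''K'+\zeta\,(G_\eps,w_\eps')\Big]dt=0 .
\end{equation}
This extends to convex $\zeta$ which vanish near $0$ and are affine for large $t$. Indeed, cut off $\zeta'$ for large $t$, and use monotone convergence for $\zeta L$ and dominated convergence for the other terms. In particular $\cA^2L$ is finite.

Take $\zeta(t)=\int_0^t(t-s)e^{s/\eps}\varphi(s)\,ds$ with $0\le\varphi\in C_c^\infty(0,\infty)$. By Fubini's theorem, \eqref{inner} gives $\eps K'=\cA L-\cA^2L-4\cA D+\eps\cA^2(G_\eps,w_\eps')$, that is,
\[
E_\eps'=-\eps^{-1}(3\cA D+\cA^2D)+\cA^2(G_\eps,w_\eps') .
\]
By \eqref{CS}, the last term is at most $(\cA^2G_\eps,w_\eps')+C\eps^{-1}\gamma_\eps\sqrt{\cA D}$. Young's inequality gives the first part of \eqref{Eineq}. The variation $w_\eps+\delta\zeta(t)\phi(x)$, with the same $\zeta$ and $\phi\in H$, gives \eqref{EL}.

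Next take $\zeta(t)=\eps\zeta_0(t/\eps)$, where $\zeta_0$ is convex, vanishes near $0$, and has $\zeta_0'=1$ for large arguments. We have $\eps|K'|\le\sqrt{2D}\,\|w_\eps'\|$ and $\|w_\eps'(\eps s)\|\le Ce^{s/2}$. So \eqref{inner}, \eqref{gamma} and Lemma \ref{exist} yield
\[
\limsup_{\eps\to0}\int_0^\infty e^{-s}\zeta_0(s)L(\eps s)\,ds\le W(w_0)\int_0^\infty e^{-s}\zeta_0'\,ds=W(w_0)\int_0^\infty e^{-s}\zeta_0\,ds .
\]
Since $s-\zeta_0(s)$ is bounded, Lemma \ref{exist} lets us replace $\zeta_0(s)$ by $s$ on both ends. Hence $\limsup\cA^2L(0)\le W(w_0)$.
\end{proof}

The next lemma is a substitute for finite speed of propagation. Its proof uses exponential weights of Agmon type.

\begin{lemma}\label{local}
Let $F=0$.
\begin{enumerate}
\item[(i)] For fixed $\eps$ and $T$, the map $(w_0,w_1)\mapsto w_\eps$ is continuous from $H\times H$ to $L^2((0,T)\times\R^N)$.
\item[(ii)] If two pairs of data agree on $\{|x|<\rho\}$, the difference of their minimizers tends to $0$ in $L^2_{loc}(\{t+|x|<\rho/4\})$ as $\eps\to0$.
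\item[(iii)] Let $N>3$ and $x=(\bar x,\hat x)\in\R^3\times\R^{N-3}$. Let $\tilde w_\eps(t,\bar x)$ be the minimizer in $\R^3$ with data $(w_0,w_1)$. Let $w_\eps$ be the minimizer in $\R^N$ with data $\chi(\hat x)(w_0,w_1)(\bar x)$, where $\chi\in C_c^\infty$ equals $1$ for $|\hat x|\le8T+8$. Then $w_\eps-\tilde w_\eps\to0$ in $L^2(\{t<T,\ |\hat x|<1\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w,\tilde w$ be the two minimizers. Put $z=w-\tilde w$, $\bar z=z(0)+tz'(0)$ and $y=z-\bar z$. In the three cases let $\varpi=1$, $\varpi=e^{-|x|/(4\eps)}$ and $\varpi=e^{-|\hat x|/(4\eps)}$, respectively. We test both Euler--Lagrange equations with $\varpi y$ and subtract. In case (iii), the equation for $\tilde w$ is used for each fixed $\hat x$ and then integrated.

We have $|\nabla\varpi|\le\varpi/(4\eps)$, and therefore
\[
\nabla z\cdot\nabla(\varpi y)\ge-\varpi\Big(\frac12|\nabla\bar z|^2+\frac{y^2}{32\eps^2}\Big).
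\]
Using the monotonicity of $|w|^{r-2}w$, and \eqref{hardyt} twice, we obtain
\[
\frac1{32\eps^2}\iint e^{-t/\eps}\varpi y^2\le\iint e^{-t/\eps}\varpi\Big[\frac12|\nabla\bar z|^2+\big(|w|^{r-1}+|\tilde w|^{r-1}\big)|\bar z|\Big].
\]
The integrals $\iint e^{-t/\eps}|w|^r$ of the minimizers are bounded in terms of the data, by comparison with $w_0+tw_1$. So H\"older's inequality gives (i). In case (ii) the right-hand side is $O(e^{-\rho/(4\eps)})$, and in case (iii) it is $O(e^{-(T+1)/\eps})$. Since $y=z$ in the regions considered, (ii) and (iii) follow.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{secA}

\step{Step 1. A priori estimates.}
We have $\|\cA^2G_\eps\|\le C\gamma_\eps/\eps$ and $\|w_\eps'\|\le\sqrt{2E_\eps}$. So \eqref{gamma} and \eqref{Eineq} give $E_\eps\le C_T$ on $[0,T]$. By Fubini's theorem and Lemma \ref{exist},
\[
\int_0^TW(w_\eps)\,dt\le e\,\eps\,\cA L(0)+C\int_0^T\cA^2W(w_\eps)\,dt\le C_T .
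\]
Along a subsequence, $w_\eps$ converges to some $w$ as stated. The convergence is also weak in $L^r((0,T)\times\R^N)$, and $w_\eps'\to w'$ weakly$^*$ in $L^\infty(0,T;L^2)$.

By dominated convergence, $G_\eps\to G(t,x,w)$ in $L^1(e^{-t/\eps_F}dt;L^2)$. The operators $\cA^2$ are uniformly bounded from this space to $L^1(0,T;L^2)$, and they converge strongly to the identity. Therefore
\begin{equation}\label{Gconv}
\cA^2G_\eps\to G(t,x,w)\quad\text{in }L^1(0,T;L^2).
\end{equation}

\step{Step 2. The limit equation.}
Apply $(1-\eps\partial_t)^2$ to \eqref{EL} and let $\eps\to0$. The functions $|w_\eps|^{r-2}w_\eps$ converge a.e.\ and are bounded in $L^{r/(r-1)}$, so we obtain the equation in \eqref{eq}. Since $\|\Delta v-|v|^{r-2}v\|_{H'}\le C(1+W(v))$, equation \eqref{EL} also gives
\[
\|w_\eps'(t)-w_1\|_{H'}\le C_Tt+\int_0^t\|\cA^2G_\eps\|\,ds .
\]
With \eqref{Gconv} this shows that $w'(0)=w_1$. Clearly $w(0)=w_0$.

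\step{Step 3. Energy inequality.}
By \eqref{gamma}, \eqref{Eineq} and \eqref{Gconv},
\[
\limsup_{\eps\to 0} E_\eps(t)\le\mathcal E(0)+\int_0^t\big(G(s,\cdot,w),w'\big)\,ds .
\]
Let $0\le\varphi\in C_c^\infty(0,T)$. Then $\int\varphi\,\cA^2W(w_\eps)\ge\int_0^T\varphi_\eps W(w_\eps)$, where $\varphi_\eps\to\varphi$ uniformly. By lower semicontinuity, $\int\varphi\,\mathcal E\le\liminf\int\varphi E_\eps$. This proves the first inequality in \eqref{energy} for a.e.\ $t$. It follows that $w$ is a weak solution, and weak continuity of $(w,w')$ extends the inequality to all $t$. The second inequality follows from the first, because $(G,w')\le\|f\|\sqrt{2\mathcal E}$. \qed

\section{Unstable solutions in three dimensions}\label{secU}

From now on $F=0$, $N=3$ and $r>6$. We write $\Box=\partial_t^2-\Delta$ and
\[
p=r-1>5,\qquad \cN(u)=|u|^{p-1}u,\qquad \tau=t+|x|,\qquad x_\perp=(x_1,x_2).
\]
We use the classical local theory. Data in $C_c^\infty$ give a unique $C^3$ solution of $\Box U+\cN(U)=0$, which propagates at unit speed and extends as long as it stays bounded.

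\subsection{Parameters}
Set
\[
a=\frac2{p-1}<\frac12,\quad q=\frac1a,\quad\beta=\min\Big\{\frac a2,\frac12-a\Big\},\quad\alpha=\frac{2q+1}{q-2},\quad\theta=\min\Big\{\frac12,\frac2{p-5}\Big\},
\]
and fix an integer $b$ such that
\begin{equation}\label{b}
(1-2a)\,b/2>1+6/\theta .
\end{equation}
The remaining parameters depend on a large number $\kappa$:
\begin{gather*}
\Lambda=(\log\kappa)^p,\qquad B=\kappa^\alpha,\qquad B_1=B^{p+1},\qquad k=\lceil B_1^{4p}\rceil,\\
\delta=k^{-2p-2},\qquad h=\delta^3,\qquad T=k^{1/\beta},\qquad\Theta=T^2h^{-20p}.
\end{gather*}
Since $\Theta$ is at most a power of $\kappa$ depending only on $p$, we can fix an even integer $M=M(p)$ with $\Theta^{100(b+1)}\le\kappa^{M-1}$ for large $\kappa$.

All statements below hold for $\kappa$ large enough, depending on $p$. Constants $C,c>0$ depend only on $p$, while $C_\kappa,c_\kappa>0$ may also depend on $\kappa$.

Let $\cR$ be the rotation by $\pi/k$ about the $x_3$-axis. A function $Y$ is \emph{antisymmetric} if $Y(\cR x)=-Y(x)$. We also put
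\[
\cT=\{|x_\perp|\le\delta\tau\},\qquad\vartheta=1+k\one_\cT .
\]

\subsection{Estimates on light cones}
For a Borel function $\Gamma$ on $[0,\infty)\times\R^3$, let
\[
S\Gamma(t,x)=\int_0^t\frac1{4\pi|t-s|}\int_{|y-x|=|t-s|}\Gamma(s,y)\,d\mathcal H^2(y)\,ds .
\]
This is the solution of $\Box u=\Gamma$ with zero data. Its adjoint $S^*$ is given by the same formula with $s\in(t,\infty)$. We set
\[
S_V\phi=S(V\phi),\qquad S_V^*\phi=S^*(V\phi),\qquad\|V\|_\cK=\sup S|V|+\sup S^*|V| .
\]
Thus $\|V\|_\cK$ bounds the norms of $S_V$ and $S^*_V$ on bounded Borel functions. For $R\in2^\Z$ define
\[
[\Gamma]_R=\sup_{s\geq0,\,\Sigma}\Big(R^{-2}\int_\Sigma\big(\Gamma^2\one_{\{R\le\tau<2R\}}\big)(s,y)\,d\mathcal H^2(y)\Big)^{1/2},
\]
where $\Sigma$ ranges over all spheres in $\R^3$. Sums over $R$ are dyadic.

\begin{lemma}\label{cones}
We have $[1]_R\le C$, $[\one_\cT]_R\le Ck^{-p-1}$ and
\begin{equation}\label{cone}
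|S\Gamma|\le\frac C\tau\sum_{R\le\tau}R^3[\Gamma]_R,\qquad\|\Gamma\|_\cK\le C\sum_RR^2[\Gamma]_R .
\end{equation}
If $Y\in H^1$ is antisymmetric in a ball $\Omega$ centered at $0$, or in $\Omega=\R^3$, then
\begin{equation}\label{hardy}
\big\|Y/|x_\perp|\big\|_{L^2(\Omega)}\le k^{-1}\|\nabla Y\|_{L^2(\Omega)} .
\end{equation}
If $Y(s)\in H^1(\R^3)$ is antisymmetric for all $s$, then
\begin{equation}\label{gain}
[Y]_R\le C(kR)^{-1/2}\sup_{s\le2R}\|\nabla Y(s)\| .
\end{equation}
\end{lemma}

\begin{proof}
The area of the part of a sphere inside a convex body is at most the surface area of that body. Applying this to a ball, and to a cylinder of radius $2\delta R$ and height $4R$, gives the first two bounds.

Let $\Gamma$ be supported in $\{R\le\tau<2R\}$. By the Cauchy--Schwarz inequality, the integrand in the $s$-integral defining $S\Gamma$ or $S^*\Gamma$ is at most $C\min\{1,R/|t-s|\}R[\Gamma]_R$, and it vanishes for $s>2R$. This gives the second bound in \eqref{cone}. On the backward cone of $(t,x)$ we have $s+|y|\le\tau\le s+|y|+2(t-s)$. So $S\Gamma=0$ if $\tau<R$, while only times with $t-s\ge\tau/4$ contribute if $\tau\ge4R$. This gives the first bound.

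The angular Fourier modes of an antisymmetric function are odd multiples of $k$, which proves \eqref{hardy}. Integrating along the rays leaving a sphere $\Sigma$ gives
\begin{equation}\label{trace}
\int_\Sigma Y^2\,d\mathcal H^2\le2\|Y\|\,\|\nabla Y\|\qquad\text{for all }Y\in H^1(\R^3).
\end{equation}
To get \eqref{gain}, apply \eqref{trace} to $Y$ times a cutoff at scale $R$, and use \eqref{hardy}.
\end{proof}

\subsection{The background solutions}
The following free wave is constructed in the Appendix. Let $P_i=\{|t-i|\le\kappa^{-2}\}$ for $i=1,\dots,M$.

\begin{proposition}\label{block}
There is a smooth antisymmetric solution $\Phi_0$ of $\Box\Phi_0=0$, with $\Phi_0'(0)=0$ and supported in $\{|x|\le t+2M+3\}$, which has the following properties. Here $V_i=\cN'(\Phi_0)\one_{P_i}$.
\begin{enumerate}
\item[(i)] $|\Phi_0|\le B\vartheta\,\tau^{-a}\min\{\tau,1/\tau\}^\beta$ and $|\Phi_0|+|\nabla\Phi_0|\le h^{-5}$.
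\item[(ii)] $\|V_i\|_\cK\le\kappa\Lambda$, \ $SV_i+S^*V_i\le\Lambda/\kappa$ on $P_i$, \ and $\|\cN'(\Phi_0)-\sum_iV_i\|_\cK\le1/\kappa$.
\item[(iii)] $g:=(S^*_{V_1}\cdots S^*_{V_M}1)(0,0)\ge c\kappa^M$.
\end{enumerate}
\end{proposition}

Let $n_0=0$, and let $n_j=j+b^{l+1}$ for $b^l\le j<b^{l+1}$, $l\ge0$. Define
\[
t_j=\Theta^{-n_j},\qquad T_j=Tt_j,\qquad I_j=\{T_{j+1}<\tau\le T_j\},\qquad\Phi_j(t,x)=t_j^{-a}\Phi_0(t/t_j,x/t_j).
\]
By the choice of $M$ and of $n_j$,
\begin{equation}\label{scales}
t_{j+1}\le t_j/\Theta,\qquad t_j^{-1}\le g^{j/100},\qquad t_{J+1}\le t_J^{b/2}\quad\text{if }J=b^l-1,\ l\ge1 .
\end{equation}

For the rest of this section fix $J\ge2$. All constants are independent of $J$. Put
\[
\Phi=\sum_{j=0}^J\Phi_j,\qquad\lambda(\tau)=\max_{0\le j\le J}\min\{\tau/t_j,t_j/\tau\}^\beta,\qquad\omega=\tau^{-a}\lambda(\tau).
\]
Then $\lambda\le1$, $\lambda(s)\le\lambda(s')\max\{s/s',s'/s\}^\beta$, and $|\Phi|\le CB\vartheta\omega$. Let $U=U^J$ be the solution of $\Box U+\cN(U)=0$ with data $(\Phi(0),0)$, and let $V=\cN'(U)$.

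\begin{lemma}\label{background}
The solution $U$ is global and antisymmetric, and
\begin{gather}
|U|\le C_\kappa\min\{\tau^{-a},t_J^{-a}\},\qquad V\le CB_1^{p-1}\frac{\lambda(\tau)}{\tau|x_\perp|},\label{Ubound}\\
\big\|(V-\cN'(\Phi_j))\one_{I_j}\big\|_\cK\le1/\kappa\qquad(0\le j\le J).\label{Vclose}
\end{gather}
\end{lemma}

\begin{proof}
Antisymmetry follows from uniqueness. Let $Z=U-\Phi=-S\cN(U)$. Suppose that $|Z|\le B_1\omega$ on some interval $[0,t^*]$, and restrict all functions to this interval. Then $|U|\le CB_1\vartheta\omega$.

We have $ap=a+2$, and $\cT$ occupies a fraction $O(\delta^2)$ of each dyadic region. Hence $\|\cN(U(s))\|\le CB_1^ps^{-a-1/2}$. Since $a<1/2$, the energy estimate gives $\|\nabla Z(s)\|\le CB_1^ps^{1/2-a}$. By \eqref{gain},
\begin{equation}\label{Zsmall}
[Z]_R\le CB_1^pk^{-1/2}R^{-a}.
\end{equation}
Now $|\cN(U)|\le C|\Phi|^p+C(B_1\omega)^{p-1}|Z|$ and $[\vartheta^p]_R\le C$. Therefore
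\[
[\cN(U)]_R\le C\big(B^p+B_1^{2p-1}k^{-1/2}\big)R^{-a-2}\lambda(R)\le CB^pR^{-a-2}\lambda(R).
\]
As $a+\beta<1$, estimate \eqref{cone} gives $|Z|\le CB^p\omega\le B_1\omega/2$. By continuity, $U$ is global and $|U|\le CB_1\vartheta\omega$.

This implies the bound on $V$, because $\vartheta^{p-1}|x_\perp|\le\tau$. It also gives $|U|\le C_\kappa\tau^{-a}$. For $t\le c_\kappa t_J$, the bound $|U|\le C_\kappa t_J^{-a}$ follows from $|\Phi|\le C_\kappa t_J^{-a}$ and Duhamel's formula. For larger $t$ it follows from the previous bound.

On $I_j$ we have $|\Phi-\Phi_j|\le CB\vartheta\tau^{-a}T^{-\beta}$, because $\Theta\ge T^2$. Outside $\cT$ we use
\[
|V-\cN'(\Phi_j)|\le C(B_1\omega)^{p-2}\big(|Z|+|\Phi-\Phi_j|\big),
\]
and inside $\cT$ we use the bound $C(kB_1\omega)^{p-1}$. With \eqref{Zsmall} this yields
\[
\big[(V-\cN'(\Phi_j))\one_{I_j}\big]_R\le CB_1^{2p-2}k^{-1/2}R^{-2}\lambda(R)\le CB_1^{-2}R^{-2}\lambda(R).
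\]
The sum of $\lambda(R)$ over the dyadic regions meeting $I_j$ is at most $C$. So \eqref{cone} gives \eqref{Vclose}.
\end{proof}

\subsection{Amplification}
We shall use that $(1+A_1+A_2)^{-1}=(1+A_1)^{-1}(1+A_2)^{-1}$ whenever $A_2A_1=0$ and the two factors exist. By causality, this applies to the operators $S_{V\one_\Omega}$, or $S^*_{V\one_\Omega}$, when $\Omega$ runs through consecutive time slices or consecutive regions $I_j$.

\begin{lemma}\label{stage}
Let $0\le j\le J$. The operators $1+S_{V\one_{I_j}}$ and $1+S^*_{V\one_{I_j}}$ are invertible on bounded Borel functions, and their inverses have norm at most $g^{1.1}$.

Let $\phi$ be continuous with $|\phi|\le1$, and let $z=(1+S^*_{V\one_{I_j}})^{-1}\phi$. There is a number $z_0\in[-g,g]$, equal to $g$ if $\phi=1$, such that
\[
|z-z_0|\le g/16\qquad\text{on }\{\tau\le2T_{j+1}\}.
\]
\end{lemma}

\begin{proof}
Rescale so that $t_j=1$. Then the supports of $V_1,\dots,V_M$ lie in $I_j$. Cut $I_j$ into $2M+1$ time slices $\Omega$, namely the sets $I_j\cap P_i$ and the slices before, between and after them. Let $A=S^*_{V\one_\Omega}$. We use \eqref{Vclose} and Proposition \ref{block}(ii).

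If $\Omega=I_j\cap P_i$, then $\|A-S^*_{V_i}\|\le1/\kappa$ and $\|\one_\Omega A\|\le2\Lambda/\kappa$. Since $A^n=A(\one_\Omega A)^{n-1}$, the Neumann series gives $(1+A)^{-1}=-S^*_{V_i}+O(\Lambda^2)$. For the other slices, $(1+A)^{-1}=1+O(1/\kappa)$. As $M$ is even, multiplying these factors gives
\[
(1+S^*_{V\one_{I_j}})^{-1}=S^*_{V_1}\cdots S^*_{V_M}+O(\kappa^{M-1}\Lambda^{M+1}).
\]
The same holds for $S$, with the order reversed. The norms are therefore at most $2(\kappa\Lambda)^M\le g^{1.1}$, and the error term is $o(g)$ as $\kappa\to\infty$.

Let $\bar z=S^*_{V_1}\cdots S^*_{V_M}\phi$ and $z_0=\bar z(0,0)$. By positivity of $S^*$, $|z_0|\le g$. The function $\bar z$ is continuous, and $\bar z=S^*_{V_1}S^*_{V_2}\phi_1$ with $|\phi_1|\le(\kappa\Lambda)^{M-2}$. The $V_i$ are supported in a ball of radius $C$ and satisfy $|V_i|+|\nabla_xV_i|\le Ch^{-5(p-1)}$. Two energy estimates give
\[
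\sup_t\big(\|\bar z(t)\|_{H^2}+\|\bar z'(t)\|_{H^1}\big)\le h^{-10p}\kappa^{M-2}.
\]
By Sobolev embedding and interpolation, the $C^{1/2}$ norm of $\bar z$ in space-time satisfies the same bound, up to a constant. On $\{\tau\le2T/\Theta\}$ we thus have $|\bar z-z_0|\le C\kappa^{M-2}=o(g)$.
\end{proof}

Fix $0\le\sigma\in C_c^\infty(\{1<|x|<2\})$ with $\int\sigma=1$, and let $\sigma_i=T_{i+1}^{-3}\sigma(\cdot/T_{i+1})$. For $2\le i\le J$, let $\psi_i$ solve
\[
\Box\psi_i+V\psi_i=0,\qquad\psi_i(0)=0,\qquad\psi_i'(0)=\sigma_i .
\]
Note that $\psi_i=0$ on $\{\tau\le T_{i+1}\}$.

\begin{lemma}\label{linear}
There are numbers $Q_i=Q_i^J\in[(g/2)^{i+1},(2g)^{i+1}]$ such that $\|\psi_i\|_{L^1(I_1)}\ge c_\kappa Q_i$ and the following holds. If $2\le i_1<\dots<i_n\le J$ and $|c_lQ_{i_l}-(-1)^l|\le1/n$ for all $l$, then $\psi=\sum_lc_l\psi_{i_l}$ satisfies
\begin{equation}\label{psibound}
|\psi|\le C_\kappa\,g^{-0.9j}\quad\text{on }I_j,\qquad0\le j\le J .
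\end{equation}
The constant does not depend on $n$ or on the indices.
\end{lemma}

\begin{proof}
To a linear combination $\psi=\sum c_i\psi_i$ we associate the measure
\[
\mu=\delta_{\{t=0\}}\otimes\psi'(0)\,dx-V\psi\,dx\,dt,
\]
so that $\psi=S\mu$. Let $\mu_j$ be the restriction of $\mu$ to $\{\tau\le T_j\}$. We write $m(\cdot)$ for total mass and $|\cdot|$ for the total variation norm.

Put $\nu_j=\mu_{j+1}+c_j\,\delta_{\{t=0\}}\otimes\sigma_j\,dx$. This measure is supported in $\{\tau\le2T_{j+1}\}$, and $\mu_j+V\one_{I_j}S\mu_j=\nu_j$. For $\phi$ and $z$ as in Lemma \ref{stage}, Fubini's theorem gives $\int\phi\,d\mu_j=\int z\,d\nu_j$. Hence
\begin{equation}\label{rec}
|m(\mu_j)-g\,m(\nu_j)|\le\frac g{16}|\nu_j|,\qquad|\mu_j|\le g|m(\nu_j)|+\frac g{16}|\nu_j| .
\end{equation}
Call a measure $\nu$ \emph{coherent} if $0<|\nu|\le8|m(\nu)|$. By \eqref{rec}:
\begin{itemize}
\item if $\nu_j$ is coherent, then $m(\mu_j)/m(\nu_j)\in[g/2,2g]$ and $|\mu_j|\le3|m(\mu_j)|$, so $\mu_j$ is coherent;
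\item if $\nu_j$ is not coherent, then $|\mu_j|\le(g/4)|\nu_j|$.
\end{itemize}

For $\psi=\psi_i$, the measure $\nu_i$ is a probability measure, and $\nu_j=\mu_{j+1}$ for $j<i$. So all $\mu_j$ with $j\le i$ are coherent, and $Q_i:=m(\mu_0)$ lies in the stated interval. Moreover
\[
-\int_{I_1}V\psi_i=m(\mu_1)-m(\mu_2)\ge\frac{m(\mu_1)}2\ge\frac{Q_i}{4g}.
\]
Since $V\le C_\kappa$ on $I_1$, the lower bound follows. The measure $\mu^i$ associated with $\psi_i/Q_i$ satisfies $|\mu_j^i|\le3(g/2)^{-j}$ for $j\le i$, and $\mu^i_j=0$ for $j>i$.

Now let $i<i'$ and $\mu=\mu^i-\mu^{i'}$. Since $m(\mu_0)=0$, no $\mu_j$ with $j\le i$ is coherent. Therefore
\[
|\mu_j|\le(g/4)^{i-j}|\mu_i|\le6\cdot2^{j-i}(g/2)^{-j}\qquad(j\le i).
\]
In the sum $\sum_l(-1)^l\mu_j^{i_l}$, group the nonzero terms in consecutive pairs, leaving at most one alone. This bounds its norm by $15(g/2)^{-j}$. So the measure associated with the function $\psi$ of the statement satisfies $|\mu_j|\le18(g/2)^{-j}$.

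Finally, $\psi$ equals the free wave with the same data minus $\sum_iS(V\one_{I_i}S\mu_i)$ on $\{\tau\le T_0\}$. On $I_j$ only the terms and the data with index $i\ge j$ contribute. The kernel of $S\circ S$ is $\frac1{8\pi}\one_{\{|x|<t\}}$, and $V\le C_\kappa t_{i+1}^{-2}$ on $I_i$. Hence, on $I_j$,
\[
|\psi|\le C_\kappa\sum_{i\ge j}t_{i+1}^{-3}(g/2)^{-i}.
\]
By \eqref{scales}, this implies \eqref{psibound}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{secB}

We now fix $\kappa$, and constants may depend on it. We take $N=3$ until Step 5.

\step{Step 1. The data.}
Let $w_0=\sum_{j\ge0}\Phi_j(0)$. The $j$-th term is supported in $\{|x|\le Ct_j\}$. Its $\dot H^s$ norm is $C_st_j^{3/2-a-s}$, and the $r$-th power of its $L^r$ norm is $Ct_j^{1-2a}$. So $w_0$ is antisymmetric, belongs to $H$, and has the regularity claimed in the theorem.

By a diagonal argument there is an infinite set $\mathcal J\subset\{b^l-1:l\ge1\}$ along which $Q_i^J$ converges, for each $i$, to a limit $\bar Q_i\ge(g/2)^{i+1}$. From now on $J\in\mathcal J$. Given $\eta>0$ and integers $2\le i_1<i_2<\cdots$, set
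\[
w_1^n=\eta\sum_{l=1}^n(-1)^l\frac{\sigma_{i_l}}{\bar Q_{i_l}},\qquad w_1=\lim_{n\to\infty}w_1^n .
\]
By \eqref{scales}, $\sum_i\|\sigma_i\|_{C^1}/\bar Q_i<\infty$. So $w_1\in C^1_c$, and $w_1-w_1^n$ is as small as we wish in $H$ if $i_{n+1}$ is large, whatever the later indices are.

\step{Step 2. Perturbed smooth solutions.}
Let $\tilde U=\tilde U_n^J$ be the solution with data $(U^J(0),w_1^n)$, and let $t_*=T_0/4$. We take $J$ so large, depending on $i_1,\dots,i_n$, that \eqref{psibound} applies to $\psi=\sum_{l\le n}(-1)^l\psi_{i_l}/\bar Q_{i_l}$. We claim that for small $\eta$ the solution $\tilde U$ exists on $[0,t_*]$, and that
\begin{equation}\label{expansion}
\tilde U=U+\eta\psi+\xi,\qquad|\xi|\le C\eta^2g^{-0.9j}\quad\text{on }I_j\cap\{t\le t_*\}.
\end{equation}
Neither $C$ nor the smallness of $\eta$ depends on $J$, on $n$ or on the indices.

For $t\le t_*$ all these functions are supported in $\{\tau\le T_0\}$. Moreover $\tilde U=U$ and $\psi=0$ on $\{\tau\le T_{i_n+1}\}$. We have
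\[
(1+S_V)\xi=-S\Gamma,\qquad\Gamma=\cN(\tilde U)-\cN(U)-V(\tilde U-U).
\]
Suppose that $|\xi|\le\eta g^{-0.9j}$ on each $I_j$ up to some time $t^*\le t_*$, and work on $[0,t^*]$. For small $\eta$ we have $|\tilde U-U|\le1$. By \eqref{Ubound}, \eqref{psibound} and \eqref{scales},
\[
|\Gamma|\le C\eta^2t_{i+1}^{-2}g^{-1.8i}\le C\eta^2g^{-1.7i}\qquad\text{on }I_i .
\]
The function $S(\Gamma\one_{I_i})$ obeys the last bound everywhere, and it vanishes for $\tau\le T_{i+1}$. To solve the equation for $\xi$ on $\{\tau\le T_j\}$ with this right-hand side, we invert successively the operators $1+S_{V\one_{I_l}}$ for $l=i,\dots,j$. By Lemma \ref{stage},
\[
|\xi|\le C\eta^2\sum_{i\ge j}g^{1.1(i-j+1)}g^{-1.7i}\le C\eta^2g^{-1.7j}\qquad\text{on }I_j .
\]
For small $\eta$, a continuity argument proves the claim.

Since $I_1\subset\{t\le t_*\}$, Lemma \ref{linear} and \eqref{expansion} give $\|\tilde U_{n+1}^J-\tilde U_n^J\|_{L^1(I_1)}\ge c\eta-C\eta^2$ for large $J$. We fix $\eta$ so small that, for some $c_0>0$ independent of $n$ and of the indices,
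\begin{equation}\label{separation}
\|\tilde U_{n+1}^J-\tilde U_n^J\|_{L^1(I_1)}\ge c_0\qquad\text{for all large }J .
\end{equation}

\step{Step 3. Identification of the limit of minimizers.}
Fix $i_1,\dots,i_n$. In this step constants may depend on these indices, but not on $J$. Let $u$ be any limit point, as in Theorem \ref{thmA}, of the minimizers with data $(w_0,w_1^n)$. We prove that
\begin{equation}\label{identify}
\tilde U_n^J\to u\quad\text{in }L^\infty(0,t_*;L^2)\qquad\text{as }J\to\infty\text{ in }\mathcal J .
\end{equation}

The functional is invariant under $w\mapsto-w\circ\cR$, and the data are invariant on $\{|x|<T_{i_n+1}\}$. By Lemma \ref{local}(ii), $u$ is antisymmetric on $\{\tau<\rho\}$, where $\rho=T_{i_n+1}/4$. In this region $\tilde U=U$ is antisymmetric as well. Outside it, $\tilde V:=\cN'(\tilde U)$ is bounded uniformly in $J$.

Put $\chi_J(t)=t^{-1}\min\{1,t/t_J\}^\beta$. Then $\lambda(\tau)/\tau\le\chi_J(t)$, and $\exp\int_0^{t_*}\chi_J\le C/t_J$. Recall that $k\ge B_1^{4p}$. So \eqref{hardy} and \eqref{Ubound} show that every $Y\in H^1$ which is antisymmetric in $\{|x|<\rho-t\}$ satisfies
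\begin{equation}\label{stab}
\|\tilde V(t)Y\|\le\tfrac14\chi_J(t)\|\nabla Y\|+C\|Y\|,\qquad\int\tilde V(t)Y^2\,dx\le\tfrac12\|\nabla Y\|^2+C\|Y\|^2 .
\end{equation}

We first apply this to $\tilde U'$, which solves $\Box\tilde U'+\tilde V\tilde U'=0$. By scaling, its data are bounded by $Ct_J^{-1}$ in $H^1\times L^2$ and by $Ct_J^{-3}$ in $C^1\times C^0$. The energy estimate and \eqref{stab} give $\|\tilde U'(t)\|_{H^1}\le Ct_J^{-2}$ on $[0,t_*]$. By \eqref{trace}, $S|\tilde U'|\le Ct_J^{-2}$. Since $\tilde V\le Ct_J^{-2}$, Kirchhoff's formula yields
\begin{equation}\label{Ut}
|\tilde U'|\le Ct_J^{-4},\qquad|\tilde U|^{p-3}\le Ct_J^{-2}.
\end{equation}

Now let $Y=u-\tilde U$ and $\Gamma=\cN(u)-\cN(\tilde U)-\tilde VY$, and define the relative energy
\[
\mathfrak e(t)=\int\Big(\frac12|Y'|^2+\frac12|\nabla Y|^2+\frac{|u|^r-|\tilde U|^r}r-\cN(\tilde U)Y\Big)dx .
\]
The energy of $u$ is the sum of $\mathfrak e$, of the constant energy of $\tilde U$, and of $\int(\tilde U'Y'-\tilde U''Y)\,dx$. By the equations for $Y$ and $\tilde U'$, the last term has time derivative $-\int\tilde U'\Gamma\,dx$. So the energy inequality for $u$ gives, as in \cite{Str},
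\[
\mathfrak e(t)\le\mathfrak e(0)+\int_0^t\!\!\int\tilde U'\,\Gamma\,dx\,ds .
\]
By Taylor's formula and \eqref{Ut},
\[
\tilde U'\Gamma\le\tfrac12(\partial_t\tilde V)Y^2+Ct_J^{-6}\big(|Y|^3+|Y|^p\big).
\]
Integrating the first term by parts in time, we get
\[
\mathfrak e(t)-\frac12\int\tilde VY^2(t)\,dx\le\mathfrak e(0)+\int_0^t\Big(\|\tilde VY\|\,\|Y'\|+Ct_J^{-6}\big(\|Y\|_{L^3}^3+\|Y\|_{L^p}^p\big)\Big)ds .
\]

The potential part of the integrand of $\mathfrak e$ lies between $c|Y|^r$ and $C(|\tilde U|^{p-1}Y^2+|Y|^r)$. At $t=0$ we have $Y'=0$, $Y=\sum_{j>J}\Phi_j(0)$ and $|\tilde U|^{p-1}\le C|x|^{-2}$. Hence $\mathfrak e(0)+\|Y(0)\|^2\le Ct_{J+1}^{1-2a}$, by the classical Hardy inequality. Set
\[
X=\|Y'\|^2+\|\nabla Y\|^2+\|Y\|^2+c\|Y\|_{L^r}^r .
\]
Using \eqref{stab} and $\|Y(t)\|^2\le\|Y(0)\|^2+\int_0^tX$, we arrive at
\[
X(t)\le\Xi(t):=Ct_{J+1}^{1-2a}+\int_0^t\Big((\chi_J+C)X+Ct_J^{-6}\big(\|Y\|_{L^3}^3+\|Y\|_{L^p}^p\big)\Big)ds .
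\]
We have $\|Y\|_{L^6}^6\le CX^3$. Interpolation between $L^2$, $L^6$ and $L^r$ then gives $\|Y\|_{L^3}^3+\|Y\|_{L^p}^p\le CX^{1+\theta}$ whenever $X\le1$.

Thus, as long as $\Xi\le t_J^{6/\theta}$, we have $\Xi'\le(\chi_J+C)\Xi$. By \eqref{scales} it follows that
\[
\Xi\le Ct_J^{-1}t_{J+1}^{1-2a}\le Ct_J^{(1-2a)b/2-1}.
\]
By \eqref{b}, the right-hand side is smaller than $t_J^{6/\theta}/2$ for large $J$. So this bound holds on all of $[0,t_*]$, and \eqref{identify} follows.

In particular, all limit points $u$ agree on $[0,t_*]$. The minimizers with data $(w_0,w_1^n)$ therefore converge in $L^1(I_1)$, as $\eps\to0$, to a function $u_n$. By \eqref{separation},
\begin{equation}\label{apart}
\|u_{n+1}-u_n\|_{L^1(I_1)}\ge c_0 .
\end{equation}

\step{Step 4. Choice of the indices.}
Let $i_1=2$, and suppose that $i_1,\dots,i_n$ have been chosen. By Step 3 there is $\eps_n<1/n$ such that the minimizer of $\mathcal F_{\eps_n}$ with data $(w_0,w_1^n)$ is within $c_0/8$ of $u_n$ in $L^1(I_1)$. By Lemma \ref{local}(i) and Step 1, we can then choose $i_{n+1}>i_n$ so large that replacing $w_1^n$ by $w_1$ moves this minimizer by at most $c_0/8$ in $L^1(I_1)$, whatever the later indices are.

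Let $w_\eps$ be the minimizers with the resulting data $(w_0,w_1)$. By \eqref{apart},
\[
\|w_{\eps_{n+1}}-w_{\eps_n}\|_{L^1(I_1)}\ge c_0/2\qquad\text{for all }n .
\]
By Theorem \ref{thmA}, there is a sequence of values of $n$ along which both $w_{\eps_n}$ and $w_{\eps_{n+1}}$ converge to weak solutions satisfying the energy inequality. These two solutions are different.

\step{Step 5. Higher dimensions.}
For $N>3$, take the data $\chi(\hat x)(w_0,w_1)(\bar x)$ of Lemma \ref{local}(iii), with $T_1$ in place of $T$. By that lemma and Step 4, the differences $w_{\eps_{n+1}}-w_{\eps_n}$ stay bounded away from $0$ in $L^1(I_1\times\{|\hat x|<1\})$. We conclude as in Step 4. \qed

\section{Appendix}

We prove Proposition \ref{block}. The wave is random, and at each time $t=i$ it focuses on layers of thickness $\ell$ and spacing $d$. Set
\[
d=\kappa^{-2},\qquad\ell=\kappa^{-\alpha},\qquad A^{p-1}=\kappa^{-1}\ell^{-2},\qquad\mathcal S=\{y:|y|\le M+2,\ \dist(y_3,d\Z)\le2\ell\}.
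\]
Then $h\ll\ell\ll d$ and $1\le A\le\kappa^{\alpha/2}$. By the choice of $\alpha$,
\begin{equation}\label{A}
A^{p-1}\ell^2=\kappa^{-1},\qquad A^{p-1}\ell^2/d=\kappa,\qquad A^{p-1}(\ell/d)^q=\kappa^{-2}.
\end{equation}

Let $\Psi$ be a radial free wave with $\Psi'(0)=0$ and $0\ne\Psi(0)\in C_c^\infty(\{|x|<1\})$. It is supported in $\{||x|-|t||\le1\}$, and each of its derivatives is $O((1+|t|)^{-1})$. By Plancherel's theorem, $\inf_t\|\Psi(t)\|>0$. Put
\[
\Psi_{t,x}(y)=h^{-3/2}\Psi\big(t/h,(x-y)/h\big).
\]
Let $\mathcal W_1,\dots,\mathcal W_M$ be independent Gaussian white noises on $\R^3$, and define
\begin{gather*}
\mathcal B_i=\frac1{\sqrt{2k}}\sum_{m=0}^{2k-1}(-1)^m(\one_{\mathcal S}\mathcal W_i)\circ\cR^m,\qquad X_i(t,x)=\langle\mathcal B_i,\Psi_{t-i,x}\rangle,\\
\Phi_0(t,x)=A\sum_{i=1}^M\big(X_i(t,x)+X_i(-t,x)\big).
\end{gather*}
Almost surely, $\Phi_0$ is a smooth antisymmetric free wave, even in time, with the required support. We show that (i)--(iii) hold with positive probability.

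\step{Step 1. The variance.}
The set $\mathcal S$ is invariant under $\cR$, so
\[
\Var X_i(t,x)=\sum_{m=0}^{2k-1}(-1)^m\int_{\mathcal S}\Psi_{t-i,x}\Psi_{t-i,\cR^mx}\,dy .
\]
Let $v_i(t,x)$ be the term with $m=0$, and let $s=|t-i|$. We have $\Psi_{t-i,x}^2\le Ch^{-1}(s+h)^{-2}$. This function is supported in a spherical shell whose plane sections have area at most $4\pi h(s+h)$.

Two such shells, with centers at distance $\varrho$, intersect inside a slab of width $4h(s+h)/\varrho$. For $m\ne0$ we have $|x-\cR^mx|\ge|x_\perp|/k$, so the $m$-th term is at most $Chk/|x_\perp|$ in modulus. It is also at most $v_i$, by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{var}
|\Var X_i-v_i|\le\min\{2kv_i,\ Chk^2/|x_\perp|\}.
\end{equation}

Slicing by horizontal planes gives
\[
v_i\le\frac C{s+h}\big|\{y_3:\ |y_3-x_3|\le s+h,\ |y_3|\le M+2,\ \dist(y_3,d\Z)\le2\ell\}\big| .
\]
Also $v_i=0$ for $|x|>s+M+3$. We distinguish the cases $s\ge d$ and $s<d$. For $t\ge0$ this gives $v_i(t,x)\le C(\Pi_0+\Pi_i)$ and $v_i(-t,x)\le C\Pi_0$, where
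\[
\Pi_0=\frac\ell{d(1+\tau)},\qquad\Pi_i=\frac\ell{\ell+|t-i|}\,\one_{\{|t-i|\le d,\ |x|\le M+4,\ \dist(x_3,d\Z)\le|t-i|+3\ell\}}\quad(1\le i\le M).
\]
Let $\Pi=\sum_{i=0}^M\Pi_i$ and $\mathcal X=\cT\cup\{\tau\le\delta\}$. Outside $\mathcal X$ we have $|x_\perp|\ge\delta^2(1+\tau)/2$, and so $hk^2/|x_\perp|\le\Pi_0$. By \eqref{var}, the standard deviation $\varsigma$ of $\Phi_0$ satisfies
\begin{equation}\label{sd}
\varsigma\le CA\,\Pi^{1/2}(1+k\one_{\mathcal X}).
\end{equation}

\step{Step 2. Pointwise bounds.}
Call an event \emph{negligible} if its probability is $O(\kappa^{-m})$ for every $m$. We have $\mathbb E\|\mathcal B_i\|_{H^{-2}}^2\le Ck$. By the equivalence of Gaussian moments, $\|\mathcal B_i\|_{H^{-2}}\le k$ for all $i$ outside a negligible event. Estimating $\Psi_{t-i,x}$ and its derivatives in $H^2(\{|y|<M+3\})$, we then get
\begin{equation}\label{crude}
|\Phi_0|+|\nabla_{t,x}\Phi_0|\le h^{-5}(1+\tau)^{-1}.
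\end{equation}
The same computation shows that $\varsigma$ is Lipschitz with constant $h^{-5}$.

For $\tau\ge h^{-11}$, estimate \eqref{crude} gives $|\Phi_0|\le\Pi_0^{1/2}$. In $\{\tau\le h^{-11}\}$ take a net of mesh $h^{12}$. It has polynomially many points in $\kappa$. So, outside a negligible event, $|\Phi_0|\le\varsigma\log\kappa$ at all of these points. By the Lipschitz bounds, $|\Phi_0|\le(\varsigma+C\Pi_0^{1/2})\log\kappa$ everywhere. With \eqref{sd}, we conclude that outside a negligible event both \eqref{crude} and
\begin{equation}\label{point}
|\Phi_0|\le CA(\log\kappa)\,\Pi^{1/2}(1+k\one_{\mathcal X})
\end{equation}
hold everywhere.

\step{Step 3. Proof of (i) and (ii).}
Assume \eqref{crude} and \eqref{point}. We have $\Pi\le C/(1+\tau)$ and $a+\beta\le1/2$. Moreover $\tau^{\beta-a}\ge\delta^{-a/2}\ge1+k$ for $\tau\le\delta$. These facts give (i).

By \eqref{A} and \eqref{point},
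\[
\cN'(\Phi_0)\le C(\log\kappa)^{p-1}\Big(\kappa^{-2}(1+\tau)^{-q}+\sum_{i=1}^MA^{p-1}\Pi_i^q\Big)+C(kB)^{p-1}(1+\tau)^{-q}\one_{\mathcal X}.
\]
Since $q>2$, Lemma \ref{cones} gives $\|(1+\tau)^{-q}\|_\cK\le C$. It also shows that the last term has $\cK$-norm at most $CB^{p-1}k^{-2}\le\kappa^{-2}$.

For a function $\Gamma(s,y_3)\ge0$, Archimedes' theorem on spherical zones gives
\[
(S\Gamma+S^*\Gamma)(t,x)=\frac12\iint_{|y_3-x_3|<|t-s|}\Gamma\,dy_3\,ds .
\]
The function $A^{p-1}\Pi_i^q$ is bounded by a sum of $O(1/d)$ such functions, one for each layer. As $q>2$, each of them has integral at most
\[
CA^{p-1}\int_0^\infty\Big(\frac\ell{\ell+s}\Big)^q(s+\ell)\,ds\le CA^{p-1}\ell^2=C/\kappa .
\]
Hence $\|A^{p-1}\Pi_i^q\|_\cK\le C/(\kappa d)=C\kappa$. A cone with vertex in $P_i$ meets only $O(1)$ of these pieces, which gives the bound $C/\kappa$ on $P_i$. This proves (ii).

\step{Step 4. Proof of (iii).}
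Let
\[
\mathcal O_i=\{|t-i|\le\ell/2,\ \dist(x_3,d\Z)\le\ell,\ |x_\perp|\ge1/2,\ |x|\le t\}.
\]
For $(t,x)\in\mathcal O_i$ the support of $\Psi_{t-i,x}$ lies in $\mathcal S$, so $v_i(t,x)\ge c$. Also $v_i(-t,x)\le C\ell/d$. By \eqref{var} and independence, $\varsigma\ge cA$ on $\mathcal O_i$.

Let $z_i\in\mathcal O_i$ for $i=1,\dots,M$. Each $\Phi_0(z_i)$ is a centered Gaussian variable, so Jensen's inequality gives
\[
\mathbb E\prod_{i=1}^MV_i(z_i)\ge\exp\Big(\sum_{i=1}^M\mathbb E\log V_i(z_i)\Big)\ge cA^{(p-1)M}.
\]

Next, $S^*\one_{\mathcal O_i}\ge c\ell^2/d$ on $\mathcal O_{i-1}$, where $\mathcal O_0=\{(0,0)\}$. Indeed, the spheres involved have radius close to $1$ and lie in $\{|y|\le s\}$. A fraction at least $c\ell/d$ of their horizontal circles lie in the layers and have radius at least $1/2$. At least half of each such circle lies in $\{|y_\perp|\ge1/2\}$.

The number $g$ is the integral of $\prod_iV_i(z_i)$ against a positive deterministic measure, which has bounded mass on $P_1\times\dots\times P_M$. Restricting this integral to $\mathcal O_1\times\dots\times\mathcal O_M$ and using \eqref{A}, we obtain
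\[
\mathbb E\,g\ge c\,(A^{p-1}\ell^2/d)^M=c\kappa^M .
\]
On the other hand, $\mathbb E\,g^2\le\kappa^C$ by \eqref{sd}. So the negligible event of Step 2 contributes only $o(1)$ to $\mathbb E\,g$. There is therefore a realization which satisfies \eqref{crude}, \eqref{point} and $g\ge c\kappa^M/2$. \qed

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \textit{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

\bibitem{CIP} M. Cadiot, A. D. Ionescu, S. Palasek, \textit{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{CPR} F. Colombini, V. Petkov, J. Rauch, \textit{Exponential growth for the wave equation with compact time-periodic positive potential}, Comm. Pure Appl. Math. 62 (2009), 565--582.

\bibitem{CCS} M. Colombo, G. Crippa, M. Sorella, \textit{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE 9 (2023), Paper No. 21.

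\bibitem{DG} E. De Giorgi, \textit{Conjectures concerning some evolution problems}, Duke Math. J. 81 (1996), 255--268.

\bibitem{GV} J. Ginibre, G. Velo, \textit{The global Cauchy problem for the non linear Klein--Gordon equation}, Math. Z. 189 (1985), 487--505.

\bibitem{JS} H. Jia, V. \v Sver\'ak, \textit{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{J} F. John, \textit{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979), 235--268.

\bibitem{L} G. Lebeau, \textit{Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques}, Bull. Soc. Math. France 133 (2005), 145--157.

\bibitem{MP} E. Mainini, D. Percivale, \textit{On the weighted inertia-energy approach to forced wave equations}, arXiv:2305.00731.

\bibitem{QZ} P. Qu, M. Zhang, \textit{Sharp non-uniqueness of weak solutions to the semilinear wave equation}, arXiv:2609.15442.

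\bibitem{ST} E. Serra, P. Tilli, \textit{Nonlinear wave equations as limits of convex minimization problems: proof of a conjecture by De Giorgi}, Ann. of Math. 175 (2012), 1551--1574.

\bibitem{ST2} E. Serra, P. Tilli, \textit{A minimization approach to hyperbolic Cauchy problems}, J. Eur. Math. Soc. 18 (2016), 2019--2044.

\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, \textit{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{S} U. Stefanelli, \textit{The De Giorgi conjecture on elliptic regularization}, Math. Models Methods Appl. Sci. 21 (2011), 1377--1394.

\bibitem{S2} U. Stefanelli, \textit{The weighted inertia-energy-dissipation principle}, arXiv:2407.20933.

\bibitem{Str} M. Struwe, \textit{On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res. Not. 2006, Art. ID 76737.

\bibitem{TT} L. Tentarelli, P. Tilli, \textit{De Giorgi's approach to hyperbolic Cauchy problems: the case of nonhomogeneous equations}, Comm. Partial Differential Equations 43 (2018), 677--698.

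\bibitem{V} M. Vishik, \textit{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I}, arXiv:1805.09426.

\end{thebibliography}
\end{document}
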